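\documentclass[11pt]{article}
\usepackage{fullpage,amsthm}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{corl}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\def\R{\mathbb{R}}
\def\P{\mathcal{P}}
\def\D{\mathcal{D}}
\def\m{\mathfrak{m}}
\def\eps{\varepsilon}
\def\Vol{\mathrm{Vol}}

\title{The renormalization group of gauge theories is a gradient flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the vector field that generates the renormalization group on the space of couplings of a renormalizable gauge theory in four dimensions. We show that, after the usual correction by a flavour rotation, it is a gradient to all orders in perturbation theory. The metric is symmetric, and its leading term is positive definite. The same holds for scalar theories in $4-\eps$ dimensions, which answers a question of Wallace and Zia. Earlier all-order formulas contain an additional antisymmetric tensor, and the gradient property itself had been tested loop by loop.

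The potential and the metric are constructed from the partition function on the round sphere. The gradient formula follows from the local renormalization group equation, applied to the conformal transformations of the sphere. At fixed points the potential reduces to the $a$-anomaly. We illustrate the construction for Yang--Mills theory and for scalar fields.
\end{abstract}

\section{Introduction}
\label{sect:intro}
Much of perturbative renormalization is by now understood in algebraic terms. Connes and Kreimer organized the counterterms by a Hopf algebra of Feynman graphs and realized the renormalization group as a one-parameter subgroup of its character group \cite{CK99,CK00}. For gauge theories, van Suijlekom showed that this group acts on the coupling constants by formal diffeomorphisms \cite{Sui09}. He also traced the relations between beta-functions back to the master equation: in a simple theory they are all expressed through one of them. In a theory like the Standard Model, however, many couplings remain independent, and the master equation does not relate their beta-functions.

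These beta-functions have long been suspected to derive from a single function. In 1974, Wallace and Zia asked whether the renormalization group is a gradient flow for a Riemannian metric on the space of couplings, and they confirmed this through three loops for scalar fields in $4-\eps$ dimensions \cite{WZ74,WZ75}. In four dimensions the statement is known as the strongest form of the $a$-theorem \cite{BIWW04}. Its weak form, which compares the two ends of a flow, is due to Komargodski and Schwimmer \cite{KS11}.

The best all-order result comes from the Weyl consistency conditions of Jack and Osborn \cite{JO90,Osb91,JO14}, see also \cite{BKRV14}. It reads
\begin{equation}
\label{eq:osborn}
\partial_I \tilde A = (\chi_{IJ} + \Omega_{IJ})\, B^J ,
\end{equation}
with $\chi$ symmetric and $\Omega$ antisymmetric. Here $B$ differs from the beta-function by an infinitesimal flavour rotation \cite{JO90,FGS13}. Equation \eqref{eq:osborn} shows that $\tilde A$ is monotonic, and it constrains the beta-functions of general gauge theories \cite{PT19}. It does not make $B$ a gradient. For instance, it allows the flow to spiral into a fixed point.

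Whether $\Omega$ can be removed has been investigated order by order. For scalar theories this is possible through five loops. At six loops the beta-function itself is not a gradient, and $B$ can be one only if the flavour rotation satisfies further conditions \cite{PS24}. For scalar--fermion theories, a large number of conditions has been derived through four loops, and they hold wherever they could be checked \cite{PRS25}. We are not aware of an argument that covers all orders.

In this paper we give such an argument. For the general renormalizable gauge theory described in Section \ref{sect:prel}, we construct formal power series $A$ and $G_{IJ}$ with
$$
\partial_I A = G_{IJ}\, B^J, \qquad G_{IJ} = G_{JI}, \qquad G(0) > 0 .
$$
Equation \eqref{eq:osborn} is a statement about the local anomaly. We work instead with the full partition function on the sphere, and remove the anomaly by a derivative with respect to the scale. A conformal transformation of the sphere then relates the first derivative of this functional to its second derivative, evaluated on the first spherical harmonics (Section \ref{sect:sphere}). The metric is symmetric because it is built from second derivatives. In Section \ref{sect:gradient} we eliminate the additional sources that a general theory requires and obtain the main result, Theorem \ref{thm:main}. Section \ref{sect:ex} contains examples.

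The use of such a Ward identity goes back to the gradient formula of Friedan and Konechny for boundary flows in two dimensions \cite{FK04} and to the work of Cuomo, Komargodski and Raviv-Moshe on line defects \cite{CKR22}. It was applied to spherical surface defects in \cite{SSS23}. At leading order, the relation between the sphere free energy and the beta-function is known from conformal perturbation theory \cite{Car88,FGKT15}. What is new here is the all-order formula in and near four dimensions, where one has to deal with the anomaly, with operators of dimension two and with theta angles.

All our statements concern formal power series. We take the local renormalization group equation (Theorem \ref{thm:lrg}) from the literature on perturbative renormalization and do not rederive it. The gradient formula is deduced from it in full.

\section{Preliminaries on the renormalization group}
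\label{sect:prel}

\subsection{Formal vector fields on the space of couplings}
\label{sect:couplings}
We consider a massless renormalizable theory in four Euclidean dimensions. The gauge group $K=\prod_i K_i$ is a product of compact simple groups and at most one factor $U(1)$; it may be trivial. The matter consists of real scalars and Weyl fermions, in a representation without gauge anomalies. Once the master equation is imposed, the independent couplings are a gauge coupling $g_i$ for each factor, the Yukawa couplings $y$ and the quartic couplings $h$. The last two range over the real vector spaces of all $K$-invariant tensors of the appropriate type. The {\it flavour group} $F$ consists of the orthogonal and unitary transformations of the matter fields that commute with $K$. It acts linearly on $y$ and $h$.

Let $\P = \R[[g,y,h]]$, with maximal ideal $\m$. As coordinates we use
$$
\lambda^I = (\log g_i,\ y,\ h).
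$$
The derivations $\partial_I = (g_i \partial_{g_i}, \partial_y, \partial_h)$ commute, and $\partial_I \m^k \subset \m^{k-1}$. The renormalization group is generated by a vector field $\beta^I \partial_I$ with $\beta^I = \mu\, d\lambda^I/d\mu \in \m^2$. Repeated indices are summed.

\begin{defn}
\label{defn:gradient}
A vector field $X^I\partial_I$ with $X^I\in\P$ is a {\rm gradient} if there are $A \in \P$ and a symmetric matrix $G$ over $\P$, with $G(0)$ positive definite, such that $\partial_I A = G_{IJ} X^J$.
\end{defn}

A change of renormalization scheme is a formal diffeomorphism of the couplings whose Jacobian is invertible over $\P$. It therefore preserves this property.

The beta-function depends on how the fields are rotated by $F$ when the scale changes. The vector field that appears in the trace of the energy-momentum tensor is
\begin{equation}
\label{eq:B}
B^I = \beta^I - (S\lambda)^I ,
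\end{equation}
where $S$ is a power series with values in the Lie algebra of $F$ \cite{JO90,FGS13}. The vector fields $B$ and $\beta$ act in the same way on $F$-invariant functions, so they define the same flow on the space of theories.

\subsection{The local renormalization group equation}
\label{sect:lrg}
Place the theory on a sphere with a metric $\gamma_{\mu\nu}$ conformal to the round one, and let the couplings depend on the point. Renormalization then requires the following further sources.
\begin{enumerate}
\item An angle $\theta_i(x)$ for each factor $K_i$, coupled to its instanton density.
\item Functions $m^a(x)$, coupled to the gauge-invariant quadratic monomials in the scalars. The value $m=0$ corresponds to conformal coupling.
\item Sources $b(x)$ of non-zero spin. These are a gauge field for $F$ and, if $K$ contains $U(1)$, a two-form coupled to the abelian field strength.
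\end{enumerate}
From now on, until Section \ref{sect:angles}, we count the angles among the $\lambda^I$. A constant angle has no effect in perturbation theory, so every function that we differentiate is independent of $\theta$. Since $\theta_i$ enters the Feynman rules only through $g_i^2 \nabla\theta_i$, we multiply a tensor component by $g_i^{-2}$ for each lower index $\theta_i$ and by $g_i^2$ for each upper one. With this convention all components lie in $\P$.

Let $W_t[\gamma,\lambda,m,b]$ be the logarithm of the renormalized partition function at the scale $\mu=e^t$. There are no infrared divergences on the sphere. The only zero modes are the constant gauge transformations, which contribute a $t$-independent term $\sum_i \dim K_i \log g_i$. At constant $\lambda$ and $m$ and at $b=0$, the derivatives of $W_t$ with respect to $t$ and to the sources are thus formal power series in $g,y,h$ and $m$. The functional $W_t$ is invariant under orientation-preserving diffeomorphisms and under constant flavour rotations.

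We use minimal subtraction, supplemented in chiral theories by the finite counterterms that restore the Ward identities.

\begin{thm}[Jack--Osborn \cite{JO90,Osb91,JO14}, see also \cite{BKRV14,Ker14}]
\label{thm:lrg}
For every function $\sigma$ there is an infinitesimal transformation $\Delta_\sigma$ of the metric and the sources such that
\begin{equation}
\label{eq:lrg}
\Delta_\sigma W_t = \int \sqrt{\gamma}\ \mathcal{A}_\sigma .
\end{equation}
The anomaly $\mathcal{A}_\sigma$ is a local expression in $\sigma$, the metric and the sources. Neither $\Delta_\sigma$ nor $\mathcal{A}_\sigma$ depends on $t$. At $b=0$ the transformation is
\begin{align*}
\Delta_\sigma \gamma_{\mu\nu} &= 2\sigma \gamma_{\mu\nu}, \qquad\qquad \Delta_\sigma \lambda^I = \sigma B^I(\lambda),\\
\Delta_\sigma m &= \sigma\left( (\Gamma-2) m + \eta R + p_I \nabla^2 \lambda^I + e_{IJ} \nabla\lambda^I\cdot\nabla\lambda^J \right) + \kappa_I\, \nabla\sigma\cdot\nabla\lambda^I + \tau\, \nabla^2\sigma ,
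\end{align*}
and $\Delta_\sigma b=0$ if in addition the $\lambda^I$ are constant. Here $R$ is the scalar curvature, and the matrix $\Gamma$ and the vectors $\eta,\tau,p_I,\kappa_I,e_{IJ}$ are $F$-covariant power series in the couplings. Their components satisfy
\begin{equation}
\label{eq:orders}
B^I,\ \eta,\ \tau \in \m^2, \qquad \Gamma,\ p_I,\ \kappa_I \in \m .
\end{equation}
\end{thm}

The theorem expresses the Weyl invariance of the bare theory in terms of the renormalized sources, using the locality of the counterterms. In its original form $\Delta_\sigma b$ contains a term $S\nabla\sigma$. Removing it by a local flavour rotation is what replaces $\beta$ by $B$, and for anomalous rotations this also shifts the angles. The orders in \eqref{eq:orders} reflect that $g$ and $y$ enter these functions at least quadratically, and that the only graph with a single quartic vertex that could renormalize $m$ is a tadpole, which vanishes at $m=0$.

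For a theory of scalar fields alone, the same derivation applies in $d=4-\eps$ dimensions without sending $\eps$ to zero \cite{JO90,JO14}. The field $B$ is replaced by $B-\eps h$, and the right-hand side of \eqref{eq:lrg} is multiplied by $e^{-\eps t}$. In this case we let $\P=\R[[h,\eps]]$ and $\m=(h,\eps)$, and we write $B$ for $B-\eps h$. Then \eqref{eq:orders} still holds. We treat both cases at once, with $d=4$ and $\eps=0$ in the first.

\section{Conformal transformations of the sphere}
\label{sect:sphere}
We now fix the round metric of radius one, for which $R=d(d-1)$, and write $\langle\,\cdot\,\rangle$ for the average over the sphere. Let $\sigma$ be the restriction of a non-zero linear function on the ambient Euclidean space. It satisfies
\begin{equation}
\label{eq:sigma}
\nabla_\mu\nabla_\nu\sigma = -\sigma\gamma_{\mu\nu}, \qquad \nabla^2\sigma = -d\,\sigma, \qquad \langle |\nabla\sigma|^2\rangle = d\, \langle\sigma^2\rangle .
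\end{equation}
The functional of interest is
$$
w[\lambda,m,b] := (\partial_t+\eps) W_t \big|_{t=0}.
$$

\begin{lma}
\label{lma:ward}
The functional $w$ is invariant under rotations, and under the infinitesimal transformation $\D := L_{\nabla\sigma}+\Delta_\sigma$ of the sources, where $L$ is the Lie derivative.
\end{lma}
\begin{proof}
Rotations are isometries. By \eqref{eq:sigma} we have $L_{\nabla\sigma}\gamma_{\mu\nu} = -2\sigma\gamma_{\mu\nu}$, so $\D$ leaves the metric fixed and acts on the sources alone. Invariance under diffeomorphisms and Theorem \ref{thm:lrg} give
$$
\D W_t = e^{-\eps t}\int\sqrt\gamma\ \mathcal{A}_\sigma .
$$
The operator $\partial_t+\eps$ commutes with $\D$ and annihilates the right-hand side.
\end{proof}

Write $z=(\lambda,m)$ for the scalar sources. For constant $z$ and $b=0$ we define a function $\Phi$ and a bilinear form $H$ by
\begin{equation*}
\Phi(z) := w[z], \qquad
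H(k,k') := \frac{1}{\langle\sigma^2\rangle}\, \frac{\partial^2}{\partial s\,\partial s'}\, w[z+s\sigma k+s'\sigma k'] \Big|_{s=s'=0}.
\end{equation*}
Here $k$ and $k'$ are constant vectors in the space of scalar sources. The form $H$ depends on $z$ and is symmetric.

At such a background, the first variation of $w$ is a rotation-invariant distribution. Its scalar components are therefore constant. Its components along $b$ vanish, since the sphere carries no invariant vector field or two-form. Hence
\begin{equation}
\label{eq:first}
\delta w = \langle\delta\lambda^I\rangle\, \partial_I\Phi + \langle\delta m^a\rangle\, \partial_a\Phi ,
\end{equation}
where $\partial_a=\partial/\partial m^a$. Finally, we set
\begin{equation}
\label{eq:V}
\rho := d(d-1)\eta - d\,\tau, \qquad V(\lambda,m) := (\Gamma-2)m+\rho, \qquad u_I := d\,(\kappa_I-p_I).
\end{equation}
Note that $\rho\in\m^2$ and $u_I\in\m$.

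\begin{prop}
\label{prop:identity}
For every constant vector $k=(f^I,n^a)$ we have
\begin{equation}
\label{eq:identity}
H\big(k,(B,V)\big) + \left( d\,f^J + f^I\partial_I B^J\right)\partial_J\Phi + \left( (d-2+\Gamma)\,n + f^I(\partial_I V+u_I)\right)^a \partial_a\Phi = 0 .
\end{equation}
\end{prop}
\begin{proof}
Consider the sources $z_s = z+s\sigma k$, with $b=0$. By Lemma \ref{lma:ward}, the variation of $w$ at $z_s$ in the direction $\D z_s$ vanishes for all $s$. We differentiate this statement at $s=0$. The result is the sum of the second variation of $w$ in the directions $\sigma k$ and $\D z_0$, and of the first variation in the direction $\partial_s\D z_s$.

The sources $z_0$ are constant. By Theorem \ref{thm:lrg} and \eqref{eq:sigma}, $\D z_0=\sigma\,(B,V)$, with no component along $b$. The second variation thus contributes $\langle\sigma^2\rangle\, H(k,(B,V))$.

For the first variation we compute, at $s=0$,
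\begin{align*}
\partial_s\D\lambda^J &= |\nabla\sigma|^2 f^J + \sigma^2 f^I\partial_I B^J ,\\
\partial_s\D m &= |\nabla\sigma|^2 \left(n+\kappa_I f^I\right) + \sigma^2\left( (\Gamma-2)n + f^I\partial_I V - d\,p_I f^I\right).
\end{align*}
The term with $e_{IJ}$ is quadratic in $s$ and drops out. By \eqref{eq:first}, the component along $b$ does not contribute, and the two expressions above enter only through their averages. Inserting $\langle|\nabla\sigma|^2\rangle=d\langle\sigma^2\rangle$ and dividing by $\langle\sigma^2\rangle$ gives \eqref{eq:identity}.
\end{proof}

\section{The gradient formula}
\label{sect:gradient}

\subsection{The sources of dimension two}
If the sources $m$ were absent, \eqref{eq:identity} would already be a gradient formula. In general, $m$ cannot simply be set to zero, because $V$ and $u_I$ do not vanish. We therefore make two separate choices: a value $m_*(\lambda)$ for the background, and for each $I$ a direction $n_I$ in which $m$ is varied together with $\lambda^I$.

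\begin{lma}
\label{lma:improve}
There are unique vectors $m_*$ and $n_I$ with components in $\P$ such that, at $m=m_*$,
\begin{align}
V &= B^I n_I , \label{eq:imp1}\\
(d-2+\Gamma)\,n_I + \partial_I V+u_I &= \left(d\,\delta_I^J+\partial_I B^J\right)\partial_J m_* . \label{eq:imp2}
\end{align}
Here $\partial_I V$ is taken at fixed $m$. The components of $m_*$ lie in $\m^2$ and those of $n_I$ in $\m$.
\end{lma}
\begin{proof}
The matrix $d-2+\Gamma$ equals $2$ modulo $\m$, so it is invertible over $\P$. Equation \eqref{eq:imp2} therefore says that $n_I=n_I[m_*]$, where
$$
n_I[m] := (d-2+\Gamma)^{-1}\left( \left(d\,\delta_I^J+\partial_I B^J\right)\partial_J m - (\partial_I\Gamma)\,m - \partial_I\rho - u_I \right).
$$
Equation \eqref{eq:imp1} then becomes
$$
2m_* = \Gamma m_* + \rho - B^I n_I[m_*].
$$
The right-hand side is an affine function of $m_*$, and its constant term lies in $\m^2$. Its linear part maps $\m^k$ into $\m^{k+1}$, because $\Gamma\in\m$, $B^I\in\m^2$ and $\partial_J\m^k\subset\m^{k-1}$. Iteration gives a unique solution, and this solution lies in $\m^2$. Then $\partial_J m_*$, $m_*$, $\partial_I\rho$ and $u_I$ all lie in $\m$, and so does $n_I$.
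\end{proof}

Let $k_I$ be the vector whose $\lambda$-component is the $I$-th basis vector and whose $m$-component is $n_I$. With $H$ evaluated at $m=m_*$, we define
\begin{equation}
\label{eq:AG}
\varphi(\lambda) := \Phi(\lambda,m_*(\lambda)), \qquad
A := -\left(d+B^J\partial_J\right)\varphi, \qquad
\widehat G_{IJ} := H(k_I,k_J) - \partial_I\partial_J\varphi .
\end{equation}
These are elements of $\P$, since $m_*\in\m$. The matrix $\widehat G$ is symmetric.

\begin{prop}
\label{prop:formula}
We have $\partial_I A=\widehat G_{IJ}B^J$.
\end{prop}
\begin{proof}
Apply Proposition \ref{prop:identity} at $m=m_*$, with $k=k_I$. By \eqref{eq:imp1}, $(B,V)=B^Jk_J$. By \eqref{eq:imp2}, the last two terms of \eqref{eq:identity} combine to
$$
\left(d\,\delta_I^J+\partial_IB^J\right)\left(\partial_J\Phi+\partial_Jm_*^a\,\partial_a\Phi\right) = \left(d\,\delta_I^J+\partial_IB^J\right)\partial_J\varphi .
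$$
Hence $H(k_I,k_J)B^J=-(d\,\delta_I^J+\partial_IB^J)\partial_J\varphi$. On the other hand,
$$
\partial_IA=-\left(d\,\delta_I^J+\partial_IB^J\right)\partial_J\varphi-B^J\partial_I\partial_J\varphi ,
$$
and the claim follows.
\end{proof}

\subsection{Positivity of the metric}
At zero coupling, the variation of the action with respect to $\lambda^I$ is an operator $O_I$ of dimension four in the free theory. It is the square of a field strength, an instanton density, a Yukawa monomial or a quartic monomial. These operators are linearly independent Hermitian conformal primaries. At separated points on the sphere, their connected two-point function is therefore
$$
\frac{c_{IJ}}{s(x,y)^8},
$$
where $s$ is the chordal distance and $c$ is a positive definite matrix.

\begin{prop}
\label{prop:positive}
The constant term of $\widehat G$ is $\widehat G_{IJ}(0)=\frac{2\pi^4}{3}\,c_{IJ}$.
\end{prop}
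\begin{proof}
Modulo $\m$ we have $d=4$, $n_I=0$ and $\partial_Im_*=0$. Also $\partial_a\Phi=0$ modulo $\m$, since the one-point functions of the quadratic monomials in the free, conformally coupled theory do not depend on $t$. Thus $\widehat G(0)$ is the difference between the second variations of $w$ on first harmonics and on constants, both taken in the $\lambda$-directions.

Let $\mathcal K_{IJ}(x,y)$ be the second functional derivative of $W_t$ at zero coupling, and let $\vartheta$ be the angle between $x$ and $y$. Averaging over the rotations that fix $x$ gives
$$
\int \mathcal K_{IJ}(x,y)\,\sigma(y)\,dy=\sigma(x)\int\mathcal K_{IJ}(x,y)\cos\vartheta\,dy .
$$
Consequently,
$$
\widehat G_{IJ}(0)=\Vol(S^4)\ \partial_t\int\mathcal K_{IJ}(x,y)\,(\cos\vartheta-1)\,dy .
$$
The distribution $\mathcal K_{IJ}$ is a local renormalization of $c_{IJ}/s^8$. Up to terms independent of $t$, it is obtained by cutting out the region $s<\delta$ and subtracting the divergences, with the logarithmic one subtracted as a multiple of $\log(\mu\delta)$. The $t$-derivative is therefore the coefficient of $\log(1/\delta)$ in the cut-off integral. Now $\cos\vartheta-1=-s^2/2$, and the volume element is $2\pi^2s^3(1-s^2/4)\,ds$. The cut-off integral equals
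$$
-\pi^2c_{IJ}\int_\delta^2\left(\frac1{s^3}-\frac1{4s}\right)ds ,
$$
and the coefficient in question is $\pi^2c_{IJ}/4$. Multiplication by $\Vol(S^4)=8\pi^2/3$ gives the result.
\end{proof}

\subsection{The theta angles}
\label{sect:angles}
It remains to remove the angles from the list of couplings. We return to the coordinates of Section \ref{sect:couplings}.

\begin{thm}
\label{thm:main}
For every theory as in Section \ref{sect:couplings}, the vector field $B$ is a gradient to all orders:
$$
\partial_IA=G_{IJ}B^J,
$$
where $A\in\P$ is given by \eqref{eq:AG} and $G$ is a symmetric matrix over $\P$ with $G(0)$ positive definite. Both $A$ and $G$ are invariant under the flavour group. For scalar theories in $4-\eps$ dimensions, the same holds for $B-\eps h$, with $A$ and $G$ formal power series in $h$ and $\eps$.
\end{thm}
\begin{proof}
Write $\widehat G$ in block form, with the couplings first and the angles second, and let $B^\theta$ denote the components along the angles. Since $A$ does not depend on $\theta$, Proposition \ref{prop:formula} reads
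$$
\begin{pmatrix}\partial A\\0\end{pmatrix}=\begin{pmatrix}P&Q\\Q^T&N\end{pmatrix}\begin{pmatrix}B\\B^\theta\end{pmatrix}.
$$
By Proposition \ref{prop:positive}, $N(0)$ is positive definite, so $N$ is invertible over $\P$. The second row gives
\begin{equation}
\label{eq:Btheta}
B^\theta=-N^{-1}Q^TB ,
\end{equation}
and the first row then gives $\partial A=GB$ with $G=P-QN^{-1}Q^T$. This matrix is symmetric. Its constant term is a Schur complement of the positive definite matrix $\widehat G(0)$, and hence is positive definite. In a scalar theory there are no angles, and $G=\widehat G$.

The data of Theorem \ref{thm:lrg} are $F$-covariant. By the uniqueness in Lemma \ref{lma:improve}, so are $m_*$ and $n_I$. The invariance of $A$ and $G$ follows.
\end{proof}

Since $A$ is $F$-invariant, \eqref{eq:B} gives
\begin{equation}
\label{eq:monotone}
\beta^I\partial_IA=B^I\partial_IA=G_{IJ}B^IB^J .
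\end{equation}
On any family of theories on which the rotation $S$ acts trivially, Theorem \ref{thm:main} is a gradient formula for the ordinary beta-function.

Next, we identify the potential at fixed points. We normalize the $a$-anomaly of a conformal theory by requiring that its partition function on a sphere of radius $r$ be proportional to $(\mu r)^{-4a}$. For a free real scalar this gives $a=1/360$.

\begin{prop}
Let $d=4$. Modulo the ideal generated by the $B^I$, we have $A=16a$.
\end{prop}
\begin{proof}
We compute modulo this ideal, which contains $B^\theta$ by \eqref{eq:Btheta}. Constant couplings are then fixed by $\Delta_\sigma$. Since $\Delta_\sigma R=-2\sigma R-6\nabla^2\sigma$, the commutativity of Weyl transformations imposes the condition $6\eta=\Gamma\tau$ \cite{Osb91}. It follows that
$$
\Delta_\sigma\left(m+\tfrac16\tau R\right)=\sigma\,(\Gamma-2)\left(m+\tfrac16\tau R\right).
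$$
The choice $m=-\tau R/6$ is thus preserved by all Weyl transformations, and it defines the conformal theory. On the unit sphere it reads $m=-2\tau$, and \eqref{eq:V} gives $V(\lambda,-2\tau)=12\eta-2\Gamma\tau=0$. By \eqref{eq:imp1}, also $V(\lambda,m_*)=0$. As $\Gamma-2$ is invertible, $m_*=-2\tau$. Hence $\varphi=\partial_tW_t=-4a$ and $A=-4\varphi=16a$.
\end{proof}

Together with Theorem \ref{thm:main}, this is the strongest form of the $a$-theorem, to all orders in perturbation theory.

\section{Examples}
\label{sect:ex}

\subsection{Yang--Mills theory}
Let $K$ be simple, and let $\lambda=\log g$. The corresponding operator is $O=\frac12F^a_{\mu\nu}F^a_{\mu\nu}$, in terms of canonically normalized fields. Wick's theorem gives $c=12\dim K/\pi^4$, so that
$$
G(0)=8\dim K .
$$
The potential can be computed independently. In minimal subtraction, the coefficient of the Euler density in the anomaly has no term of order $g^2$ \cite{JO90}. At this order, the $t$-dependence of $W_t$ therefore comes from the zero-mode term $\dim K\log g$, with $g$ evaluated at the inverse radius. With $a_0$ the free value of $a$, this gives
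$$
\varphi=-4a_0-\dim K\cdot B+O(g^4),\qquad A=16a_0+4\dim K\cdot B+O(g^4).
$$
As $B$ is proportional to $g^2$ at leading order, we find $g\,\partial_gA=8\dim K\cdot B+O(g^4)$, in agreement with Theorem \ref{thm:main}.

For a single coupling this is only a check on the normalization. The content of the theorem lies in theories with several couplings. In the Standard Model, for example, it expresses the flow of the three gauge couplings, the Yukawa matrices and the Higgs coupling through one function $A$ and one symmetric metric, at every loop order.

\subsection{Scalar fields in $4-\eps$ dimensions}
Consider the interaction $\frac1{4!}h_{ijkl}\phi_i\phi_j\phi_k\phi_l$, for any number of real fields. Then
$$
c(h,h)=\frac{h_{ijkl}h_{ijkl}}{24\,(4\pi^2)^4},\qquad G(0)(h,h)=\frac{h_{ijkl}h_{ijkl}}{36\,(16\pi^2)^2}.
$$
Again there is an independent check. On the unit sphere,
$$
\int s(x,y)^{-2\Delta}\,dy=\pi^{d/2}\,2^{d-2\Delta}\,\frac{\Gamma(d/2-\Delta)}{\Gamma(d-\Delta)},
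$$
where $\Gamma$ is now the Gamma function. For $\Delta=2(d-2)$ this tends to $\pi^2/48$ as $\eps\to0$. The term of $W_t$ quadratic in $h$ is thus $\frac{\pi^4}{36}\,c(h,h)\,e^{2\eps t}\,(1+O(\eps))$. It contributes $-\frac{\pi^4}{3}\,\eps\,c(h,h)$ to $A$, and the derivative of this expression is indeed $G(0)$ applied to $-\eps h$.

Theorem \ref{thm:main} has the following consequence for critical exponents. It does not rely on unitarity, which is not available in non-integer dimension.

\begin{corl}
Let $h_*$ be a zero of $\beta-\eps h$ or of $B-\eps h$, whose components are real formal Puiseux series in $\eps$ vanishing at $\eps=0$. Then $h_*$ is a zero of $B-\eps h$, and the derivative of $B-\eps h$ at $h_*$ is diagonalizable over the field of real Puiseux series. In particular, its eigenvalues are real to all orders in $\eps$.
\end{corl}
\begin{proof}
The real Puiseux series form a real closed field. Over this field $G(h_*)$ is positive definite, because $G(0)$ is. The first claim then follows from \eqref{eq:monotone}. Differentiating the gradient formula at $h_*$ shows that the product of $G(h_*)$ with the derivative of $B-\eps h$ is the Hessian of $A$. This derivative is therefore self-adjoint with respect to $G(h_*)$, and the spectral theorem applies.
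\end{proof}

\begin{rem}
The coefficients of $B$, $A$ and $G$ are linear combinations of contractions of the tensor $h$ along graphs, with weights that do not depend on the number of fields. For sufficiently many fields, distinct graphs give linearly independent contractions. Theorem \ref{thm:main} is thus a system of identities between the weights, indexed by four-regular graphs with one marked vertex $v$. The terms of $G_{IJ}B^J$ correspond to the subgraphs with four legs that avoid $v$, just as the terms of the Connes--Kreimer coproduct do.

Take $d=4$, and suppose that the only edge cuts with at most four edges are those that isolate a vertex. Then only $G(0)B$ contributes. The identity says that the weight in $B$ of the graph with $v$ removed, multiplied by its symmetry factor, does not depend on $v$. This is the known completion invariance of primitive periods \cite{Sch10}. Theorem \ref{thm:main} extends it to graphs with arbitrary subdivergences.
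\end{rem}

\section{Outlook}
The Slavnov--Taylor identities can be imposed on the Hopf algebra of graphs, where they generate a Hopf ideal \cite{Sui09}. It would be interesting to have a similar description of the identities found here, in terms of the coaction of that Hopf algebra on vacuum graphs with one or two marked vertices. This could also decide whether $A$ and $G$ can always be built from irreducible graphs alone, as one does in explicit computations. We have not shown this: our construction may produce reducible contractions through $m_*$, $n_I$ and $N^{-1}$.

Proposition \ref{prop:identity} and Lemma \ref{lma:improve} use little about the dimension. We expect the same method to apply to classically marginal theories in two, three and six dimensions, once the corresponding sources are included.

Finally, the positivity of $G$ was obtained from its leading term. The Ward identity itself is not tied to perturbation theory, but we do not know whether the metric \eqref{eq:AG} remains positive at strong coupling.

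\end{document}
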